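\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Rat}{\mathcal{R}}
\newcommand{\ID}{\mathbb{D}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\term}{\emph}
\let\eps\epsilon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Athm}{Theorem}
\renewcommand{\theAthm}{\Alph{Athm}}
\numberwithin{equation}{section}

\begin{document}

\title[Approximation by Interpolating Blaschke Products]
      {Every Inner Function Is a Uniform Limit\\
       of Interpolating Blaschke Products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 30J10; Secondary 30E05, 30H05, 30H20}
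\keywords{Interpolating sequence, Blaschke product, inner function,
Bergman space}

\begin{abstract}
We show that for every inner function $u$ in the unit disk and every
$0<\eps\le 1/2$ there is a Blaschke product $b$ with
$\|u-b\|_\infty\le\eps$ and
\begin{equation*}
   (1-|a|^2)|b'(a)|\ge \eps^C
\end{equation*}
at each of its zeros $a$, where $C$ is an absolute constant. This answers
the question of Garnett and Jones whether interpolating Blaschke products
are dense in the inner functions. The bound is optimal apart from the value
of $C$.

It follows that the unit ball of $H^\infty$ is the closed convex hull of the
interpolating Blaschke products, and that a norm dense set of multipliers of
the Bergman space $A^p$ have closed range and an interpolating zero sequence.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Write $H^\infty$ for the algebra of bounded analytic functions in the unit
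disk $\ID$, and $\|\cdot\|$ for the supremum norm. A function in $H^\infty$
is \term{inner} if its boundary values have modulus one almost everywhere.
Let $\psi(z,a)=|z-a|/|1-\bar az|$ be the pseudo-hyperbolic distance. For a
sequence $\Z$ in $\ID$, counted with multiplicity, put
\begin{equation*}
   \Lambda(\Z)=\sup_z\sum_{a\in\Z}\bigl(1-\psi(z,a)^2\bigr).
\end{equation*}
A Blaschke product $b$ with zero sequence $\Z$ is called
\term{interpolating} if
\begin{equation*}
   \delta(b)=\inf_{a\in\Z}\,(1-|a|^2)|b'(a)|>0.
\end{equation*}
By Carleson's theorem \cite{Car58} this holds exactly when every bounded
function on $\Z$ is the restriction of a function in $H^\infty$. We count
unimodular constants as Blaschke products with $\delta(b)=1$.

Luecking \cite{Lue03} characterized the interpolating sequences for the
Bergman space $A^p$ by estimates for the $\bar\partial$-equation. His proof
rests on the stability of interpolation: the points of an interpolating
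sequence can be moved a little along their radii without losing the
property. Our starting point is the complementary question, whether
interpolation can always be produced by a small perturbation. The natural
objects to perturb are the multipliers of $A^p$, which are the functions in
$H^\infty$. The zeros of such a function are carried by its inner factor,
and Frostman \cite{Fro35} showed that every inner function is a uniform
limit of Blaschke products. We are thus led to a problem posed by Garnett
\cite[Chapter~X]{Gar81} and Jones \cite{Jon81}:
\begin{quote}
\emph{Can every Blaschke product be approximated uniformly by interpolating
Blaschke products?}
\end{quote}

There are many partial results. Jones \cite{Jon81} approximated unimodular
functions on the circle by quotients of interpolating Blaschke products. Li
\cite{Li92} treated Blaschke products whose zeros form suitable clusters,
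and related the problem to multiplication operators on the Bergman space.
Marshall and Stray \cite{MS96} gave a positive answer for finite products of
interpolating Blaschke products. Garnett and Nicolau \cite{GN96} proved that
the interpolating Blaschke products span a dense subspace of $H^\infty$, and
O'Neill \cite{ONe97} showed that their closed convex hull contains a small
ball. The closest results are due to Hjelle and Nicolau \cite{HN06}, who
approximated the \emph{modulus} of any inner function, and to Nicolau and
Su\'arez \cite{NS12}, who joined any inner function to one with
$\Lambda(\Z)<\infty$ by a path, up to invertible factors. We know of no
earlier solution of the problem itself. Our main result is the following.

\begin{Athm}\label{thm:A}
  There is an absolute constant $C$ with the following property. For every
  inner function $u$ and every $0<\eps\le1/2$ there is a Blaschke product
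  $b$, with zero sequence $\Z$, such that
  \begin{equation*}
     \|u-b\|\le\eps,\qquad \delta(b)\ge\eps^C,\qquad
     \Lambda(\Z)\le C\log(1/\eps).
  \end{equation*}
  Moreover, $u$ can be joined to $b$ by a norm continuous path of inner
  functions lying within $\eps$ of $u$.
\end{Athm}

Both bounds have the right form. If $u=z^N$ and $\eps<1/2$, Rouch\'e's
theorem gives $b$ exactly $N$ zeros in the disk $|z|<(2\eps)^{1/N}$. For
$N=2$ this forces $\delta(b)\le2\sqrt{2\eps}$, and for large $N$ it forces
$\Lambda(\Z)\ge\log(1/2\eps)$.

Here is the plan of the proof. A Blaschke product $B$ can be perturbed
within the inner functions by any small $\theta\in H^\infty$ for which
$B\bar\theta\in H^\infty$. The main task is to choose $\theta$ so that
$B+\theta$ is not very small on the whole of any hyperbolic disk of a fixed
size. We can prescribe $\theta$ at a sparse set of nodes, but a node placed
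to repair one disk changes $\theta$ on all the larger ones. We therefore let
each node slide along a geodesic ray of its own, and choose all the
positions at once by a fixed point theorem. At a fixed point the nodes are
automatically sparse, with a constant that does not depend on the size of
the perturbation.

Section~\ref{sec:background} sets up the geometry and proves the estimate
that gives this sparseness. Section~\ref{sec:interp} solves the
interpolation problem for $\theta$, and section~\ref{sec:fixed} contains the
fixed point argument. In section~\ref{sec:separate} we separate the zeros of
the resulting function and finish the proof of Theorem~\ref{thm:A}.
Section~\ref{sec:bergman} gives consequences for $H^\infty$ and for the
Bergman space. Where a lemma adapts a known argument, we say so.

\section{Background and auxiliary results}\label{sec:background}

Theorem~\ref{thm:A} is conformally invariant, and until
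section~\ref{sec:bergman} we work in the upper half-plane $\IH$. There we
put
\begin{equation*}
   b_a(z)=\frac{z-a}{z-\bar a},\qquad \psi(z,a)=|b_a(z)|,\qquad
   1-\psi(z,a)^2=\frac{4\im z\,\im a}{|z-\bar a|^2},
\end{equation*}
and $(1-|z|^2)|f'(z)|$ is replaced by $2\im z\,|f'(z)|$. For a finite set
$\Z$ we write $b_\Z=\prod_{a\in\Z}b_a$. A set is \term{$s$-separated} if its
points are at mutual distance $\psi\ge s$. The letters $C$ and $c$ denote
positive constants, which are absolute unless we say otherwise.

We use two standard facts. The first is the inequality
\begin{equation}\label{eq:harnack}
   1-\psi(z,a)^2\le\frac{1+r}{1-r}\bigl(1-\psi(z',a)^2\bigr)
   \qquad\text{if }\psi(z,z')\le r.
\end{equation}
The second is that $\Lambda(\Z)\le CA$ if $\sum_{a\in\Z\cap Q}\im a\le A|I|$
for every square $Q=I\times(0,|I|]$ over an interval $I$; see
\cite[Lemma~VI.3.3]{Gar81}.

For $z\in\IH$ let $D(z)$ and $D'(z)$ be the closed Euclidean disks with
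center $z$ and radii $\frac12\im z$ and $\frac14\im z$. For analytic $f$ put
\begin{equation*}
   M_f(z)=\max_{D(z)}|f|,\qquad m_f(z)=\max_{D'(z)}|f|.
\end{equation*}
Let $z_j=x_j+iy_j$ be an enumeration of the points
\begin{equation*}
   (2m+1)2^n+i\,2^{n-2},\qquad m,n\text{ integers}.
\end{equation*}
We call the segment $T_j=\{x_j+is:0<s\le y_j\}$ a \term{tooth} and $z_j$ its
\term{top}. Two different teeth satisfy
\begin{equation}\label{eq:teeth}
   |x_j-x_k|\ge4\min(y_j,y_k).
\end{equation}
Let $S_j$ be the union of the disks $D(a)$ with $a\in T_j$. A point $w$ of
$S_j$ has $|\re w-x_j|\le\im w\le\frac32y_j$, so \eqref{eq:teeth} shows that
the sets $S_j$ are pairwise disjoint. There is an absolute constant $r_0<1$
such that every pseudo-hyperbolic disk of radius $r_0$ contains one of the
disks $D(z_j)$.

The first lemma is the familiar extension of Frostman's shift, which is the
case of constant $\theta$.

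\begin{lemma}\label{lem:shift}
  Let $B$ be inner and let $\theta\in H^\infty$ satisfy $\|\theta\|\le1/2$.
  Suppose that $B\bar\theta$ is the boundary function of some
  $\tilde\theta\in H^\infty$. Then $u=(B+\theta)/(1+\tilde\theta)$ is inner,
  $\|u-B\|\le4\|\theta\|$, and $|u|\ge|B+\theta|/2$.
\end{lemma}

\begin{proof}
We have $\|\tilde\theta\|=\|\theta\|$, and on the boundary
$|B+\theta|=|1+B\bar\theta|$. Also
$u-B=(\theta-B\tilde\theta)/(1+\tilde\theta)$.
\end{proof}

The next lemma, also standard, says what we gain by keeping a function from
being small on the disks $D(z_j)$.

\begin{lemma}\label{lem:criterion}
  Let $0<\eta\le1/2$ and let $u$ be an inner function with
  $M_u(z_j)\ge\eta$ for all $j$. Then $u$ is a Blaschke product, and its
  zero sequence satisfies $\Lambda(\Z)\le C\log(1/\eta)$. Moreover, there is
  an absolute constant $K\ge1$ such that every component of
  $\{|u|<\eta^K\}$ has pseudo-hyperbolic diameter at most $1/2$.
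\end{lemma}

\begin{proof}
Given $z$, choose $w$ with $\psi(z,w)\le r_0$ and $|u(w)|\ge\eta$. If $S$ is
the singular factor of $u$, then
\begin{equation*}
   \sum_{a\in\Z}\bigl(1-\psi(w,a)^2\bigr)+2\log\frac1{|S(w)|}
   \le2\log\frac1\eta .
\end{equation*}
By \eqref{eq:harnack} and Harnack's inequality, the same sum at $z$ is at
most $C\log(1/\eta)$. This bounds $\Lambda(\Z)$. It also shows that $S$ is
bounded away from zero, so $S$ is constant.

Suppose that $|u|<\eta^K$ on an arc $\gamma$ joining a point $z$ to the
circle $\psi(z,\cdot)=1/2$, and choose $w$ as before. By Beurling's
projection theorem, either $w\in\gamma$ or the harmonic measure of $\gamma$
at $w$, relative to $\IH\setminus\gamma$, is at least an absolute constant
$c\in(0,1)$. Hence $|u(w)|\le\eta^{cK}$, which is impossible if $K>1/c$.
\end{proof}

The following estimate will keep our nodes sparse. It is essential that the
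bound does not depend on $\alpha$. The use of two levels with comparable
logarithms goes back to Carleson's contour construction
\cite[Chapter~VIII]{Gar81}.

\begin{lemma}\label{lem:packing}
  There is an absolute constant $\Lambda_1$ with the following property. Let
  $0<\alpha\le1/4$ and let $g\in H^\infty$ with $\|g\|\le2$. Let $\Z$
  consist of points $a_j\in T_j$, at most one from each tooth, such that
  \begin{equation*}
     M_g(z_j)\le\alpha^{3/2}\qquad\text{and}\qquad m_g(a_j)\ge\alpha .
  \end{equation*}
  Then $\Lambda(\Z)\le\Lambda_1$.
\end{lemma}

\begin{proof}
Put
\begin{equation*}
   v=\frac{\log^+\bigl(|g|/\alpha^{3/2}\bigr)}{\log(1/\alpha)} .
\end{equation*}
This function is subharmonic and locally Lipschitz, and $0\le v\le2$. Hence
$\Delta(v^2)\ge2|\nabla v|^2$ in the sense of distributions. The Riesz
decomposition of $v^2$ gives
\begin{equation*}
   \int_{\IH}\log\frac1{\psi(z,\zeta)}\,|\nabla v(z)|^2\,dA(z)\le4\pi
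   \qquad(\zeta\in\IH).
\end{equation*}
Let $I$ be an interval of length $\ell$, and take $\zeta$ at height $\ell$
above its midpoint. On $Q^*=3I\times(0,3\ell]$ we have
$\log(1/\psi)\ge\frac12(1-\psi^2)\ge\im z/(10\ell)$, and so
\begin{equation}\label{eq:energy}
   \int_{Q^*}|\nabla v|^2\,\im z\,dA\le C\ell .
\end{equation}

Now fix $a_j=x_j+ih$ in $\Z$, and let $A(s)$ be the mean of $v$ over
$D(x_j+is)$. Then $A(y_j)=0$. There is a point of $D'(a_j)$ where
$v\ge1/2$, and the disk of radius $h/4$ about it lies in $D(a_j)$. By
subharmonicity $A(h)\ge1/8$. Since $A(s)$ is the mean of $v(x_j+s(i+w))$
over $|w|\le1/2$, differentiation and the Cauchy--Schwarz inequality give
\begin{equation*}
   s^2|A'(s)|^2\le C\int_{D(x_j+is)}|\nabla v|^2\,dA
\end{equation*}
for almost every $s$. A point $z$ lies in $D(x_j+is)$ only if $s\le2\im z$.
Therefore
\begin{equation*}
   \frac1{64}\le\Bigl(\int_h^{y_j}|A'(s)|\,ds\Bigr)^2
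   \le\frac1h\int_h^{y_j}s^2|A'(s)|^2\,ds
   \le\frac Ch\int_{S_j}|\nabla v|^2\,\im z\,dA .
\end{equation*}
So $\im a_j$ is at most a constant times the last integral.

Consider the points of $\Z$ in $Q=I\times(0,\ell]$. By \eqref{eq:teeth} at
most one of them lies on a tooth with $y_j>\ell$, and its height is at most
$\ell$. For the others the sets $S_j$ are disjoint subsets of $Q^*$. Thus
\eqref{eq:energy} gives $\sum_{a\in\Z\cap Q}\im a\le C\ell$, and the lemma
follows.
\end{proof}

\section{Interpolating where a Blaschke product is small}\label{sec:interp}

For a finite Blaschke product $B$, let $\K(B)$ be the finite dimensional
space of rational functions that are bounded at infinity and whose poles,
with multiplicity, are among those of $B$. For a rational function $V$ write
$V^*(z)=\overline{V(\bar z)}$, so that $V^*=\bar V$ on $\IR$ and $B^*=1/B$.
Every $\theta\in\K(B)$ belongs to $H^\infty$, and so does $B\theta^*$. Hence
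the small elements of $\K(B)$ may be used in Lemma~\ref{lem:shift}. In this
section $\|\cdot\|$ is the supremum over $\IR$.

We want to prescribe the values of $\theta\in\K(B)$ at points where $B$ is
small. This cannot be done with uniform bounds at simple zeros of $B$ (see
Dyakonov \cite{Dya18}), so we give each node a companion at which $B$ is
small as well. We begin with Jones's interpolation formula \cite{Jon83}, in
which we replace the exponential factors by rational ones.

\begin{lemma}\label{lem:jones}
  Let $\Z=\{a_1,\dots,a_N\}$ be $s$-separated, with
  $\Lambda(\Z)\le\Lambda$. Let $\sigma=0$ or $\sigma=1/4$, put
  $a_j'=a_j+\sigma\im a_j$, and let $\Z'$ be the sequence of these points.
  There is a linear map $J\colon\ell^\infty(\Z)\to\K(b_\Z b_{\Z'})$ such
  that $Jw=w$ on $\Z$ and $\|J\|\le C(s,\Lambda)$.
\end{lemma}

\begin{proof}
Number the points so that $\im a_j$ is nonincreasing. Put
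\begin{equation*}
   k_a(z)=1-b_a(z)=\frac{2i\im a}{z-\bar a},\qquad
   d_a(z)=\frac{1+b_a(z)}2=\frac{z-\re a}{z-\bar a},
\end{equation*}
and
\begin{equation*}
   F_j=k_{a_j}k_{a_j'}\prod_{i\ne j}b_{a_i}\prod_{i>j}d_{a_i'} .
\end{equation*}
Then $F_j\in\K(b_\Z b_{\Z'})$, and $F_j(a_i)=0$ for $i\ne j$.

On $\IR$ we have $|d_a|^2+\frac14|k_a|^2=1$, so $|k_a|^2\le8(1-|d_a|)$. Also
$|k_{a_j}|\le2|k_{a_j'}|$ there. Hence on $\IR$
\begin{equation*}
   \sum_j|F_j|\le16\sum_j\bigl(1-|d_{a_j'}|\bigr)\prod_{i>j}|d_{a_i'}|\le16,
\end{equation*}
because the last sum telescopes.

It remains to bound $|F_j(a_j)|$ from below. The first two factors
contribute at least $1/2$. By separation,
$\prod_{i\ne j}|b_{a_i}(a_j)|\ge e^{-C(s)\Lambda}$. If $\im z\ge\im a$, then
\begin{equation*}
   |d_a(z)|^2=1-\frac{2\im z\,\im a+(\im a)^2}{|z-\bar a|^2}
   \ge1-\tfrac34\bigl(1-\psi(z,a)^2\bigr)\ge4^{-(1-\psi(z,a)^2)} .
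\end{equation*}
So the last product is at least $2^{-\Lambda(\Z')}$ at $a_j$, and
$\Lambda(\Z')\le C\Lambda$ by \eqref{eq:harnack}. We may therefore take
$Jw=\sum_jw_jF_j/F_j(a_j)$.
\end{proof}

If $B$ vanishes on $\Z$, then $\K(b_\Z)\subset\K(B)$. The next lemma is an
approximate form of this inclusion.

\begin{lemma}\label{lem:transfer}
  Let $\Z$ be finite and $s$-separated, with $\Lambda(\Z)\le\Lambda$, and
  let $C_J=C(s,\Lambda)$ be the constant of Lemma~\ref{lem:jones}. Let $B$
  be a finite Blaschke product with $|B|\le\beta$ on $\Z$, where
  $C_J\beta\le1/2$. Then for every $U\in\K(b_\Z)$ there is
  $\theta\in\K(B)$ with
  \begin{equation*}
     \|\theta-U\|\le2C_J\beta\,\|U\| .
  \end{equation*}
\end{lemma}

\begin{proof}
Let $\Rat$ be the space of rational functions that are bounded at infinity
and have no poles other than simple ones on $\Z\cup\bar\Z$. Thus
$\Rat=b_\Z^{-1}\K(b_\Z^2)$. This space contains $\K(b_\Z)$ and is invariant
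under $V\mapsto V^*$. For $V\in\Rat$ the function $b_\Z V$ is analytic in
$\IH$ and bounded there by $\|V\|$. With $J$ from Lemma~\ref{lem:jones} for
$\sigma=0$, define linear operators on $\Rat$ by
\begin{equation*}
   SV=b_\Z^{-1}\,J\bigl((Bb_\Z V)|_\Z\bigr),\qquad S'V=(SV^*)^* .
\end{equation*}
Both have norm at most $q=C_J\beta\le1/2$. By construction $BV-SV$ has no
poles in $\IH$. By reflection, $V/B-S'V$ has no poles in the lower
half-plane.

Put $U_0=(1-SS')^{-1}U$, $V=S'U_0$ and $\theta=U_0-BV$. Then $U_0=U+SV$, and
so
\begin{equation*}
   \theta=U-(BV-SV),\qquad \theta/B=U_0/B-S'U_0 .
\end{equation*}
The first formula shows that $\theta$ has no poles in $\IH$. The second
shows that its poles in the lower half-plane are among those of $B$. Since
$\theta$ is bounded on $\IR$, it belongs to $\K(B)$. Finally,
\begin{equation*}
   \|\theta-U\|\le(1+q)\|V\|\le\frac{(1+q)q}{1-q^2}\,\|U\|\le2q\,\|U\|.
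   \qedhere
\end{equation*}
\end{proof}

\begin{proposition}\label{prop:interp}
  Given $\Lambda$, there are constants $\beta_0>0$ and $C_0$, depending only
  on $\Lambda$, with the following property. Let $\Z$ be a finite set with
  at most one point on each tooth and no other points, and suppose that
  $\Lambda(\Z)\le\Lambda$. Let $B$ be a finite Blaschke product with
  $m_B(a)\le\beta_0$ for all $a\in\Z$. Then for every
  $w\in\ell^\infty(\Z)$ there is $\theta\in\K(B)$ with $\theta=w$ on $\Z$
  and $\|\theta\|\le C_0\|w\|_\infty$.
\end{proposition}

\begin{proof}
Form $\Z'$ with $\sigma=1/4$. The points $a$ and $a'$ lie in $D'(a)$, and
the disks $D(a)$, $a\in\Z$, are disjoint. So any two distinct points
$z,\zeta$ of $\Z\cup\Z'$ satisfy $|z-\zeta|\ge\frac14\im z$, and hence
$\psi(z,\zeta)\ge1/9$. Also $\Lambda(\Z\cup\Z')\le C\Lambda$, and
$|B|\le\beta_0$ on $\Z\cup\Z'$.

Let $U=Jw\in\K(b_{\Z\cup\Z'})$ be given by Lemma~\ref{lem:jones}, and apply
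Lemma~\ref{lem:transfer} to the set $\Z\cup\Z'$. If $\beta_0$ is small
enough, we obtain $\theta_1\in\K(B)$ with
$\|\theta_1-U\|\le\frac12\|w\|_\infty$. Thus
$\|\theta_1\|\le C(\Lambda)\|w\|_\infty$, and
$|\theta_1-w|\le\frac12\|w\|_\infty$ on $\Z$ by the maximum principle.
Repeating this with the error $w-\theta_1|_\Z$ and summing the resulting
geometric series gives $\theta$.
\end{proof}

\section{Choosing the nodes}\label{sec:fixed}

We use Kakutani's theorem \cite{Kak41} in the following form. Let $X$ be a
nonempty compact convex subset of a finite dimensional space. If $T$ assigns
to each $x\in X$ a nonempty convex set $T(x)\subset X$, and the graph of $T$
is closed, then $x\in T(x)$ for some $x$.

\begin{theorem}\label{thm:main}
  There are absolute constants $\lambda_0>0$ and $C_1$ with the following
  property. For every Blaschke product $B$ and every
  $0<\lambda\le\lambda_0$ there is $\theta\in H^\infty$ such that
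  $B\bar\theta\in H^\infty$, $\|\theta\|\le C_1\lambda\le1/2$, and
  \begin{equation}\label{eq:goal}
     M_{B+\theta}(z_j)\ge\lambda^2\qquad\text{for all }j.
  \end{equation}
\end{theorem}

\begin{proof}
Let $\Lambda_1$ be the constant of Lemma~\ref{lem:packing}. Let $\beta_0$
and $C_0$ be the constants of Proposition~\ref{prop:interp} for
$\Lambda=3\Lambda_1$, and put $C_1=2C_0$. Choose $\lambda_0$ so that for
$\lambda\le\lambda_0$
\begin{equation}\label{eq:small}
   \lambda^{1/2}\le\min(\beta_0,1/4),\qquad C_1\lambda\le1/2,\qquad
   \lambda^{3/4}-C_1\lambda\ge\lambda^2 .
\end{equation}

\emph{Step 1: the nodes.} Suppose first that $B$ is a finite Blaschke
product. Let $E$ be the set of indices $j$ with
$M_B(z_j)\le\lambda^{3/4}$. It is finite, because $\{|B|\le1/2\}$ is a
compact subset of $\IH$. For $j\notin E$, inequality \eqref{eq:goal} holds
for every $\theta$ with $\|\theta\|\le C_1\lambda$, by \eqref{eq:small}. So
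we may assume that $E$ is nonempty and consider only $j\in E$.

The function $s\mapsto m_B(x_j+is)$ is continuous, is less than
$\lambda^{1/2}$ at $s=y_j$, and tends to $1$ as $s\to0$. Let $y_j^*$ be the
largest $s<y_j$ at which it equals $\lambda^{1/2}$. For $t=(t_j)$ in the
cube $[0,1]^E$ define
\begin{equation*}
   a_j(t_j)=x_j+i\bigl(y_j^*+t_j(y_j-y_j^*)\bigr),\qquad
   \Z(t)=\{a_j(t_j):j\in E\},
\end{equation*}
and write $\Lambda(t)=\Lambda(\Z(t))$. By \eqref{eq:harnack} the function
$\Lambda(t)$ is continuous. At every node we have
$m_B(a_j(t_j))\le\lambda^{1/2}\le\beta_0$. Lemma~\ref{lem:packing}, with
$g=B$ and $\alpha=\lambda^{1/2}$, gives
\begin{equation}\label{eq:bottom}
   \Lambda(0)\le\Lambda_1 .
\end{equation}

\emph{Step 2: the values at the nodes.} For each $j\in E$ choose a
continuous path $\gamma_j\colon[0,1]\to\IC\setminus\{0\}$ with
$|\gamma_j(s)-B(a_j(s))|\le\lambda$ for all $s$. A small translate of a
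polygonal approximation will do. Put $w_j=2\lambda\gamma_j/|\gamma_j|$. Then
$w_j$ is continuous, $|w_j|=2\lambda$, and
\begin{equation}\label{eq:values}
   |B(a_j(s))+w_j(s)|\ge|\gamma_j(s)+w_j(s)|-\lambda\ge\lambda .
\end{equation}

\emph{Step 3: the fixed point.} Let
$Y=\{\theta\in\K(B):\|\theta\|\le C_1\lambda\}$, a compact convex set. If
$\Lambda(t)<3\Lambda_1$, put
\begin{equation*}
   Y(t)=\{\theta\in Y:\theta(a_j(t_j))=w_j(t_j)\text{ for all }j\in E\},
\end{equation*}
and otherwise put $Y(t)=Y$. These sets are convex, and they are nonempty by
Proposition~\ref{prop:interp}. The graph of $t\mapsto Y(t)$ is closed,
because the constraints depend continuously on $t$ and are imposed on a
relatively open subset of the cube.

Choose continuous functions $\phi,\chi\colon[0,\infty)\to[0,1]$ with
\begin{gather*}
   \phi=1\text{ on }[0,\lambda^2],\qquad
   \phi=0\text{ on }[\lambda^{3/2},\infty),\\
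   \chi=1\text{ on }[0,2\Lambda_1],\qquad
   \chi=0\text{ on }[3\Lambda_1,\infty).
\end{gather*}
For $(t,\theta)\in[0,1]^E\times Y$ let $T(t,\theta)=\{t'\}\times Y(t)$,
where
\begin{equation*}
   t_j'=\chi(\Lambda(t))\,\phi\bigl(M_{B+\theta}(z_j)\bigr).
\end{equation*}
Thus a node rises on its tooth only when $B+\theta$ is very small near the
top. Kakutani's theorem gives a pair $(t,\theta)$ with $\theta\in Y(t)$ and,
writing $f=B+\theta$,
\begin{equation}\label{eq:fixed}
   t_j=\chi(\Lambda(t))\,\phi\bigl(M_f(z_j)\bigr)\qquad(j\in E).
\end{equation}

\emph{Step 4: the cutoff $\chi$ is inactive.} If $\Lambda(t)\ge3\Lambda_1$,
then \eqref{eq:fixed} gives $t=0$, contrary to \eqref{eq:bottom}. Hence
$\Lambda(t)<3\Lambda_1$. So $\theta$ takes the prescribed values, and by
\eqref{eq:values}
\begin{equation}\label{eq:large}
   |f(a_j(t_j))|\ge\lambda\qquad(j\in E).
\end{equation}
If $t_j>0$, then \eqref{eq:fixed} shows that $M_f(z_j)\le\lambda^{3/2}$.
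Since $\|f\|\le2$, we can apply Lemma~\ref{lem:packing} with $g=f$ and
$\alpha=\lambda$ to the nodes with $t_j>0$. They contribute at most
$\Lambda_1$ to $\Lambda(t)$. The nodes with $t_j=0$ form a subset of $\Z(0)$
and also contribute at most $\Lambda_1$. Therefore
$\Lambda(t)\le2\Lambda_1$, and $\chi(\Lambda(t))=1$.

Now suppose that $M_f(z_j)<\lambda^2$ for some $j\in E$. Then
\eqref{eq:fixed} gives $t_j=1$, so $a_j(t_j)=z_j$. But then
\eqref{eq:large} says that $|f(z_j)|\ge\lambda$, a contradiction. This
proves \eqref{eq:goal} for finite Blaschke products.

\emph{Step 5: infinite products.} Let $B_n$ be the partial products of $B$.
They converge to $B$ locally uniformly and, along a subsequence, almost
everywhere on $\IR$. Let $\theta_n\in\K(B_n)$ be the functions just
constructed. Passing to a further subsequence, we may assume that
$\theta_n\to\theta$ weak-$*$ in $L^\infty(\IR)$, and hence locally uniformly
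in $\IH$. By dominated convergence, $B_n\bar\theta_n\to B\bar\theta$
weak-$*$. Since $H^\infty$ is weak-$*$ closed, $\theta$ and $B\bar\theta$
belong to $H^\infty$. The bound $\|\theta\|\le C_1\lambda$ and the
inequalities \eqref{eq:goal} pass to the limit.
\end{proof}

\section{Separating the zeros}\label{sec:separate}

Theorem~\ref{thm:main} and Lemmas~\ref{lem:shift} and \ref{lem:criterion}
show that every Blaschke product is a uniform limit of Blaschke products
with $\Lambda(\Z)<\infty$. Together with the theorem of Marshall and Stray
\cite{MS96}, this already answers the question of Garnett and Jones. To get
a power of $\eps$ we prove a quantitative form of their result. Like them,
we apply different Frostman shifts to different factors. The coloring
argument is the one used for Mills's lemma \cite[Chapter~X]{Gar81}.

\begin{proposition}\label{prop:separate}
  There is an absolute constant $\eta_0>0$ with the following property. Let
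  $0<\eta\le\eta_0$ and let $u$ be an inner function with
  $M_u(z_j)\ge\eta$ for all $j$. Then there is a Blaschke product $b$ with
  \begin{equation*}
     \|u-b\|\le\eta/2\qquad\text{and}\qquad\delta(b)\ge\eta^C .
  \end{equation*}
  It is joined to $u$ by a norm continuous path of inner functions lying
  within $\eta/2$ of $u$.
\end{proposition}

\begin{proof}
We may assume that $u$ is not constant. By Lemma~\ref{lem:criterion} it is a
Blaschke product, and its zero sequence $\Z$ satisfies
$\Lambda(\Z)\le N$ for an integer $N\le C\log(1/\eta)$. Put $\tau=\eta^K$.
Each component $\Omega$ of $\{|u|<\tau\}$ has diameter at most $1/2$, and
$|u|=\tau$ on its boundary. Let $P_\Omega$ be the Blaschke product formed
with the zeros of $u$ in $\Omega$, and let $n_\Omega$ be its degree. Then
$1\le n_\Omega\le2N$, since any two of these zeros have
$1-\psi^2\ge3/4$. By the minimum principle,
\begin{equation}\label{eq:rest}
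   |u/P_\Omega|\ge\tau\qquad\text{on }\Omega .
\end{equation}

We first color the components. For $\Omega\ne\Omega'$ put
\begin{equation*}
   W(\Omega,\Omega')=\sum_{a\in\Z\cap\Omega}\ \sum_{a'\in\Z\cap\Omega'}
   \bigl(1-\psi(a,a')^2\bigr).
\end{equation*}
This is symmetric, and its sum over all $\Omega'\ne\Omega$ is at most
$n_\Omega N$. We claim that there is a coloring with $30N$ colors such that,
for every $\Omega$, the sum over the other components of the same color is
at most $n_\Omega/30$. For a finite family of components, take a coloring
that minimizes the total of $W$ over pairs of equal color. If the claim
failed at $\Omega$, we could lower the total by recoloring $\Omega$. The
general case follows by a diagonal argument and Fatou's lemma.

Fix $\Omega$, and let $a'$ run over the zeros in the other components of the
same color. Some zero $a\in\Omega$ has
$\sum_{a'}(1-\psi(a,a')^2)\le1/30$. By \eqref{eq:harnack} the corresponding
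sum is at most $1/10$ at every point of $\Omega$. So if $G$ is a Blaschke
product formed with any of the points $a'$, then
\begin{equation}\label{eq:G}
   |G(z)|^2\ge\tfrac9{10}\quad\text{and}\quad
   2\im z\,|G'(z)|\le\tfrac1{10}\qquad(z\in\Omega),
\end{equation}
where the second inequality comes from the Schwarz--Pick lemma.

Next we give each component a level. Let $c_l=\tau^2100^{-l}$ for
$1\le l\le2N$. The intervals $[c_l/10,10c_l)$ are disjoint, and $P_\Omega$
has fewer than $2N$ critical points in $\IH$. Choose $l=l(\Omega)$ so that
no critical value of $P_\Omega$ has its modulus in $[c_l/10,10c_l)$.

Group together the components that have the same color and the same level.
This gives a finite factorization $u=\prod_\nu u_\nu$, where $u_\nu$ is a
Blaschke product with the zeros in the group $\nu$. Let $c_\nu$ be the
number $c_l$ belonging to that group, and define
\begin{equation*}
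   b=\prod_\nu b_\nu,\qquad b_\nu=\frac{u_\nu-c_\nu}{1-c_\nu u_\nu}.
\end{equation*}
We have $\|b_\nu-u_\nu\|\le3c_\nu$. If $\eta_0$ is small enough, then
\begin{equation}\label{eq:error}
   \sum_\nu\|b_\nu-u_\nu\|\le90N\sum_lc_l\le N\tau^2\le\tau/2 .
\end{equation}
Thus $b$ is inner and $\|u-b\|\le\tau/2\le\eta/2$. In particular
$M_b(z_j)\ge\eta/2$ for all $j$, so $b$ is a Blaschke product by
Lemma~\ref{lem:criterion}. Replacing each $c_\nu$ by $sc_\nu$,
$0\le s\le1$, gives the required path.

Let $\zeta$ be a zero of $b$, say $u_\nu(\zeta)=c_\nu$. Then
$|u(\zeta)|<\tau$, so $\zeta$ lies in some component $\Omega$. This
component belongs to the group $\nu$, for otherwise $u_\nu$ would divide
$u/P_\Omega$, and \eqref{eq:rest} would give $|u_\nu(\zeta)|\ge\tau$. Hence
$u_\nu=P_\Omega G$ with $G$ as in \eqref{eq:G}, and
\begin{equation*}
   c_\nu\le|P_\Omega(\zeta)|\le1.1\,c_\nu .
\end{equation*}
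The disk of radius $c_\nu/2$ about $P_\Omega(\zeta)$ contains no critical
value of the proper map $P_\Omega\colon\IH\to\ID$. So a branch of the
inverse maps this disk into $\IH$ and sends its center to $\zeta$. The
Schwarz lemma gives $2\im\zeta\,|P_\Omega'(\zeta)|\ge c_\nu/2$. With
\eqref{eq:G} we obtain
\begin{equation*}
   2\im\zeta\,|b_\nu'(\zeta)|\ge2\im\zeta\,|u_\nu'(\zeta)|
   \ge0.9\cdot\frac{c_\nu}2-\frac{1.1\,c_\nu}{10}\ge\frac{c_\nu}3 .
\end{equation*}
The product of the $u_\mu$ with $\mu\ne\nu$ divides $u/P_\Omega$, so its
modulus at $\zeta$ is at least $\tau$. By \eqref{eq:error}, the product of
the corresponding $b_\mu$ has modulus at least $\tau/2$ there. Therefore
\begin{equation*}
   2\im\zeta\,|b'(\zeta)|\ge\frac{c_\nu\tau}6\ge\frac{\tau^3100^{-2N}}6
   \ge\eta^C. \qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $u$ be inner and let $\lambda>0$ be small. By Frostman's theorem
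\cite[Chapter~II]{Gar81} there is a point $a$ with $|a|\le\lambda$ such that
$B=(u-a)/(1-\bar au)$ is a Blaschke product. Then $\|u-B\|\le4\lambda$. Take
$\theta$ from Theorem~\ref{thm:main}. By Lemma~\ref{lem:shift} the function
$u_1=(B+\theta)/(1+\tilde\theta)$ is inner,
$\|u_1-B\|\le4C_1\lambda$, and $M_{u_1}(z_j)\ge\lambda^2/2$ for all $j$.

Apply Proposition~\ref{prop:separate} to $u_1$ with $\eta=\lambda^2/2$. We
obtain a Blaschke product $b$ with $\|u-b\|\le C_2\lambda$, where
$C_2=4C_1+5$, and with $\delta(b)\ge\lambda^C$. Since
$M_b(z_j)\ge\lambda^2/4$, Lemma~\ref{lem:criterion} bounds $\Lambda$ of its
zero sequence by $C\log(1/\lambda)$. Replacing $a$ by $sa$ and $\theta$ by
$s\theta$, $0\le s\le1$, joins $u$ to $B$ and $B$ to $u_1$. The proposition
supplies the rest of the path, and the whole path stays within $C_2\lambda$
of $u$.

Taking $\lambda=\eps/C_2$ proves the theorem for $\eps$ up to an absolute
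constant $\eps_0$. For $\eps_0<\eps\le1/2$ we use the function obtained for
$\eps_0$ and increase $C$.
\end{proof}

\section{Connection with the Bergman space}\label{sec:bergman}

We return to the unit disk. Marshall \cite{Mar76} proved that the unit ball
of $H^\infty$ is the norm closed convex hull of the Blaschke products. With
Theorem~\ref{thm:A} this gives the first statement below, which completes
the results of \cite{GN96} and \cite{ONe97}. The second is part of
Theorem~\ref{thm:A}, and it removes the invertible factors from the main
theorem of \cite{NS12}.

\begin{corollary}
  The closed unit ball of $H^\infty$ is the norm closed convex hull of the
  interpolating Blaschke products. Every path component of the set of inner
  functions contains an interpolating Blaschke product.
\end{corollary}

For $0<p<\infty$ let $A^p$ be the space of analytic functions in
$L^p(\ID,dA)$, and let $I^p_\Z$ be the subspace of those that vanish on
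$\Z$. A sequence is \term{interpolating for $A^p$} if restriction to $\Z$
maps $A^p$ onto the sequences with $\sum_{a\in\Z}|c_a|^p(1-|a|^2)^2<\infty$.
As in \cite{Lue03}, put
\begin{gather*}
   k_\Z(z)=\frac{|z|^2}2\sum_{a\in\Z}\frac{(1-|a|^2)^2}{|1-\bar az|^2},\\
   \sigma_\Z(z)=\prod_{a\in\Z}\psi(z,a)
      \exp\Bigl[\tfrac12\bigl(1-\psi(z,a)^2\bigr)\Bigr].
\end{gather*}
We need three known results.
\begin{enumerate}
\item A separated sequence is interpolating for $A^p$ if its upper uniform
  density is less than $1/p$ (Seip \cite{Sei93}; see
  \cite[Section~6]{Lue03}). This density is zero when $\Lambda(\Z)<\infty$.
\item If $\Z$ is interpolating for $A^p$ and $p\ge1$, then the equation
  $(1-|z|^2)\bar\partial v=g$ can be solved with bounds in
  $L^p(e^{pk_\Z}\,dA)$ \cite[Theorem~A]{Lue03}.
\item For $F\in I^p_\Z$ we have $\|F/\sigma_\Z\|_p\le C_p\|F\|_p$, where
  $C_p$ depends only on $p$ (\cite{Lue96}; see \cite[Section~2]{Lue03}).
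\end{enumerate}

\begin{corollary}
  The products $f=bh$, with $b$ an interpolating Blaschke product and $h$
  invertible in $H^\infty$, are norm dense in $H^\infty$. If $\Z$ is the
  zero sequence of such an $f$, then for every $0<p<\infty$ the sequence
  $\Z$ is interpolating for $A^p$ and $fA^p=I^p_\Z$. For $p\ge1$ the
  equation $(1-|z|^2)\bar\partial v=g$ can be solved with bounds in
  $L^p(e^{pk_\Z}\,dA)$.

  Moreover, the function $b$ of Theorem~\ref{thm:A} satisfies
  $\|bF\|_p\ge C_p^{-1}\eps^C\|F\|_p$ for all $F\in A^p$.
\end{corollary}

\begin{proof}
Let $f_0\in H^\infty$ and $\eps>0$. Let $O$ be an outer function whose
boundary modulus is $3$ where $|f_0|<2\eps$ and $1$ elsewhere. Then
$|f_0+\eps O|\ge\eps$ almost everywhere on the circle. So $f_0+\eps O=uh$,
with $u$ inner and $h$ invertible in $H^\infty$. Approximating $u$ by
Theorem~\ref{thm:A} proves the density.

The zero sequence of an interpolating Blaschke product $b$ is separated and
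has $\Lambda(\Z)<\infty$. So (1) and (2) give the statements about
interpolation and the $\bar\partial$-equation. Since
$\sigma_\Z\le e^{\Lambda(\Z)/2}|b|$, inequality (3) gives
\begin{equation*}
   \|F/b\|_p\le C_p\,e^{\Lambda(\Z)/2}\|F\|_p\qquad(F\in I^p_\Z).
\end{equation*}
Hence $fA^p=bA^p=I^p_\Z$. The last statement follows from this inequality
and the bound $\Lambda(\Z)\le C\log(1/\eps)$.
\end{proof}

\end{document}
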